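\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xcolor}
\usepackage[framemethod=tikz]{mdframed}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\err}{\mathrm{err}}
\newenvironment{wrapper}{\begin{mdframed}[hidealllines=true,backgroundcolor=gray!20,roundcorner=10pt]}{\end{mdframed}}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}}

\title{Sublinear Space for $(1+\epsilon)$-Approximate Matching Size\\ in Random-Order Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
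We study the space needed to estimate the size of a maximum matching in one pass over a randomly ordered stream of edges. Two recent results mark the ends of the known trade-off. Farhadi, Hajiaghayi and Monemizadeh [2026] obtain a constant-factor approximation with $O(\log^2 n)$ bits, and Farhadi, Hajiaghayi and Mahdavi [2026] obtain a $(1+\eps)$-approximation with $n\cdot\polylog(n)$ bits. To our knowledge, no ratio below $2$ was known with $o(n)$ bits.

We show that sublinear space suffices for every constant accuracy. For each $\eps>0$ there is a $c>0$ such that one pass and $O(n/2^{(\log n)^c})$ bits give a $(1+\eps)$-approximation on general graphs. Our starting point is the sublinear-\emph{time} algorithm of Bhattacharya, Kiss and Saranurak [STOC'23], which samples edges until the remaining useful edges form a sparse graph, and then runs a local algorithm on that graph without ever listing it. We show how to do this in a stream when there is not even one bit of memory per node.
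\end{abstract}

\section{Introduction}

Maximum matching is among the most studied problems on graph streams. This paper is about its value version, with memory smaller than the number of nodes.

\paragraph{The model.} The input is a simple graph $G$ on a known set of $n$ nodes. The graph is arbitrary, and its edges arrive once each, in uniformly random order. The algorithm makes a single pass, and we measure its memory in bits. Let $\mu(G)$ be the size of a maximum matching. A number $\tilde\mu$ is an $(\alpha,\beta)$-approximation if $\tilde\mu\le\mu(G)\le\alpha\tilde\mu+\beta$, and an $\alpha$-approximation if this holds with $\beta=0$.

\medskip
An algorithm that ends up holding a constant-approximate matching needs $\Omega(n\log n)$ bits, already when $G$ is a random perfect matching. Assadi, Khanna and Li~\cite{AKL17} asked how well $\mu(G)$ can be estimated in less space than it takes to find a matching. For random-order streams, the most one could hope for is the following.

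\begin{wrapper}
\begin{question}\label{q:main}
Is there, for every constant $\eps>0$, a single-pass algorithm that $(1+\eps)$-approximates $\mu(G)$ in a random-order stream using $o(n)$ bits?
\end{question}
\end{wrapper}

\paragraph{Previous Work.} Table~\ref{tab} shows two lines of work. The first uses very little space. Kapralov, Khanna and Sudan~\cite{KKS14} obtained a polylogarithmic ratio. Kapralov et al.~\cite{KMNT20} improved it to $O(\log^2n)$, and to a constant when the edges are sampled with replacement. Very recently, Farhadi, Hajiaghayi and Monemizadeh~\cite{FHMo26} reached a constant ratio in random order. On bounded-degree graphs one can get additive error $\eps n$ by simulating local algorithms~\cite{MMPS17,PS18}.

The second line allows $n\cdot\polylog(n)$ bits and finds an actual matching. Bernstein~\cite{Ber20} achieved the ratio $1.5+\eps$, and Assadi and Behnezhad~\cite{AB21} went slightly below $1.5$. Very recently, Farhadi, Hajiaghayi and Mahdavi~\cite{FHMa26} achieved $1+\eps$. These algorithms store a subgraph that contains their answer, so they cannot run in $o(n)$ space. We know of no earlier $o(n)$-space algorithm with any ratio below $2$ on general graphs.

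\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
Reference & Graphs & Approximation & Space (bits)\\ \hline\hline
Greedy & all & $2$ & $O(n)$\\ \hline
\cite{KKS14} & all & $\polylog(n)$ & $\polylog(n)$\\ \hline
\cite{MMPS17,PS18} & bounded degree & $(1,\eps n)$ & $O(\log n)$\\ \hline
\cite{KMNT20} & all & $O(\log^2n)$ & $O(\log^2n)$\\ \hline
\cite{FHMo26} & all & $O(1)$ & $O(\log^2n)$\\ \hline
\cite{Ber20,AB21} & all & about $1.5$ & $n\cdot\polylog(n)$\\ \hline
\cite{FHMa26} & all & $1+\eps$ & $n\cdot\polylog(n)$\\ \hline
\textbf{This paper} & all & $1+\eps$ & $n/2^{(\log n)^{\Omega_\eps(1)}}$\\ \hline
\end{tabular}
\caption{Single-pass algorithms for matching size in random order, for constant $\eps$.}\label{tab}
\end{table}

\paragraph{Our Results.} We answer Question~\ref{q:main} in the affirmative. The saving over linear space exceeds every power of $\log n$.

\begin{wrapper}
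\begin{thm}\label{thm:main}
For every $\eps>0$ there are a constant $c>0$ and a single-pass algorithm that, given the edges of any $n$-node graph $G$ in random order, uses $O_\eps\big(n/2^{(\log n)^c}\big)$ bits and returns a $(1+\eps)$-approximation to $\mu(G)$ with probability at least $1-\eps$. The number of edges need not be known in advance.
\end{thm}
\end{wrapper}

\paragraph{Our Techniques.} We build on the idea behind the sublinear-time algorithm of Bhattacharya, Kiss and Saranurak~\cite{BKS23a}, which adapts~\cite{Ber20} and was found independently in~\cite{BRR23}. A small sample of edges assigns a state to every node. The edges that still matter, called underfull there, are few, and each can be recognized from the states of its endpoints. A local algorithm can theref ore be run on them, although they are never listed. In our setting this plan meets three obstacles.

First, one such sparsification does not give ratio $1+\eps$. As in~\cite{McG05,BKS23b}, we perform a constant number of them, each aimed at a node set $F$ defined locally by the earlier ones. Membership in $F$ depends on edges that the algorithm does not see. Here we use two ideas of~\cite{FHMa26}: deactivate a node when its load \emph{from $F$} becomes large, and estimate the indicator of $F$ by a signed function of a sample. Our Section~\ref{sec:schematic} is a reworking of their sampling lemma, designed so that it can be evaluated locally.

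Second, we cannot store the states. In the rounds that deal with high degrees, we measure loads only against a small random set of nodes, as in round compression~\cite{CLMMOS18}, and we store only that set. A node's state can then be estimated from any short piece of the stream. When an edge arrives, we hold it while we test its far endpoint on the edges that follow. Nodes that were deactivated early fail this test quickly, so few edges are held at any time. The test is unreliable near the threshold. To cope with this, we use a second threshold and count all borderline nodes towards the degrees that the algorithm keeps bounded.

Third, the local algorithm discovers a node only after much of the stream has passed. We therefore draw the algorithm's edge samples lazily, using a fresh time interval when a node is first discovered. The samples obtained in this way have exactly the distribution that the analysis assumes, whatever the order of discovery.

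\paragraph{Remarks.} Our saving is $n^{o(1)}$, and the constant $c$ decays very quickly with $\eps$. We do not know whether $n^{1-\Omega_\eps(1)}$ bits suffice. Also, if additive error $\eps n$ is acceptable and the number of edges is known, then our algorithm reads only an $\eps$ fraction of the stream in expectation (Theorem~\ref{thm:add}).

\section{Preliminaries}\label{sec:prelim}

\paragraph{Key Notations:} We take $\eps$ to be small and $n$ to be large in terms of $\eps$. A \emph{constant} may depend on $\eps$, and $O_\eps(\cdot)$ hides such constants. Plain $O(\cdot)$ and $\Omega(\cdot)$ hide absolute ones. ``Whp'' means with probability $1-O_\eps(n^{-3})$.

Until Section~\ref{sec:mult}, $G=(V,E)$ is a \emph{multigraph} with at most $n^2$ edges and $N$ nodes, where $n^{1/3}\le N=O_\eps(n)$. Loops are ignored. A \emph{pair} is a set of two nodes, and many edges may lie on one pair. For $F\subseteq V$ and a set $\Gamma$ of pairs, $G[F,\Gamma]$ consists of the edges that lie on pairs of $\Gamma$ inside $F$.

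\paragraph{Local rules:} Our algorithm makes a constant number $R$ of calls to a subroutine, and each call adds edges to a subgraph $H$ of $G$. Let $H_r$ be this subgraph after $r$ calls, with $H_0=\emptyset$. The edges that one call adds on one pair form a \emph{link}. A link is identified by its pair and its call number, regardless of how many edges it has. We write $\deg_H(v)$ for the number of links at $v$. The algorithm also draws a constant number of random \emph{seeds} of $O_\eps(\log n)$ bits.

\begin{definition}
The $t$-\emph{ball} of $v$ is the set of links that have an endpoint at distance less than $t$ from $v$. A set $F\subseteq V$ is $t$-\emph{local} if a fixed rule decides whether $v\in F$ from $v$, its $t$-ball and the seeds. It is \emph{local} if it is $t$-local for a constant $t\ge1$. A matching is local if the mate of each node, or its absence, is determined in the same way.
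\end{definition}

Local rules can be composed. They also stay local as $H$ grows, since links carry their call numbers. We will use three lemmas about them.

\begin{lem}\label{lem:balls}
Let $H$ be random with $\E\sum_v\deg_H(v)^2\le CN$. For all $t$ and $\beta>0$ there is an $s=s(C,t,\beta)$ such that, in expectation, at most $\beta N$ nodes have more than $s$ links in their $t$-ball.
\end{lem}
\begin{proof}
If $X$ is a random node set with $\E|X|\le xN$, then by Cauchy--Schwarz it has at most $\sqrt{Cx}\,N$ neighbors in expectation. Start from the nodes of degree above $d$, for which $x=C/d^2$, and add neighbors $t$ times. For large $d$, the resulting set has expected size at most $\beta N$. Every other node has at most $td^t$ links in its $t$-ball.
\end{proof}

The next lemma evaluates a local rule, on average, from a small sample of $H$. It assumes nothing about degrees or multiplicities. The proof is in Appendix~\ref{app:estimator}.

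\begin{lem}\label{lem:estimator}
For all $t,s\ge1$ and $\lambda,\delta\in(0,1)$ there is a $\Xi\ge1$ with the following property. Let $F$ be $t$-local, and let $F'$ consist of the nodes of $F$ whose $t$-ball has at most $s$ links. Sample each edge of $H$ independently with probability $\lambda$. Then there are numbers $\xi_v$ with
\[ |\xi_v|\le\Xi \qquad\text{and}\qquad \big|\E\,\xi_v-\one[v\in F']\big|\le\delta, \]
where the expectation is over the sample. The number $\xi_v$ is computed from the seeds, the $t$-ball of $v$ in the sampled graph, and the number of sampled edges in each link of that ball.
\end{lem}

The last lemma is a version of McGregor's reduction~\cite{McG05}, in the local form used in~\cite{BKS23b}. We need it for guarantees that hold in expectation, so we prove it in Appendix~\ref{app:boost}.

\begin{lem}\label{lem:boost}
For all $\eps,c_0\in(0,1)$ there are $\eta\in(0,\eps]$ and $R$ with the following property. Let $G^\circ$ be a random subgraph of $G$, independent of the seeds. Suppose that each of up to $R$ calls {\sc Match}$(\Gamma,F)$, where $\Gamma$ is determined by the seeds and $F$ is local, returns a local matching $M'$ of $G[F,\Gamma]$ with
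\begin{equation}\label{eq:oracle}
\E|M'|\ \ge\ c_0\cdot\E\,\mu(G^\circ[F,\Gamma])-\eta N/c_0 .
\end{equation}
Then $R$ calls produce a local matching $M$ of $G$ with $\E|M|\ge\E\,\mu(G^\circ)-3\eps N$.
\end{lem}

\section{A Schematic Algorithm}\label{sec:schematic}

In this section we describe {\sc Match} without regard to space (see Figure~\ref{fig}), and prove~\eqref{eq:oracle} for an absolute constant $c_0$. This fixes $\eta$ and $R$ through Lemma~\ref{lem:boost}. We also show, by induction on $r$, that
\begin{equation}\label{eq:inv}
\E\sum_v\deg_{H_r}(v)^2=O_\eps(N).
\end{equation}

\paragraph{Parameters.} Consider the $r$-th call, and let its input $F$ be $t$-local. We omit the index $r$ when it is clear. Using~\eqref{eq:inv} for $H_{r-1}$ and Lemma~\ref{lem:balls}, choose these constants in order.
\begin{itemize}
\item $s$, so that in expectation at most $\eta N$ nodes have more than $s$ links in their $t$-ball.
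\item $\lambda$, a power of $1/2$ with $t\lambda\le\eps/(10(R+1)^2)$.
\item $\Xi$, from Lemma~\ref{lem:estimator} with $\delta=\eta^2$. Put $\beta:=\eta^4/\Xi^2$.
\item $K$, so that in expectation at most $\beta N$ nodes have more than $K$ nodes within distance $2t$.
\item $w$, a power of $1/4$ with $Kw\le\beta$ and $\sqrt w\le\eps/(100(R+1)^2)$.
\end{itemize}
Next, set
\[ L_1:=\big\lfloor(\log n)^{3^{-R}}\big\rfloor,\qquad L_{r+1}:=L_r^3,\qquad \theta=\theta_r:=4^{-L_r}. \]
Thus $1/\theta$ exceeds every power of $\log n$, and $L_R\le(\log n)^{1/3}$. Let $w_0$ be the largest power of $1/4$ that is at most $n^{-3}$, and define
\[ w_j:=4^jw_0,\qquad \rho_j:=\max(w_j,\theta),\qquad \ell_j:=w_j/\sqrt{\rho_j}. \]
Define $j^*$ and $J$ by $w_{j^*}=\theta$ and $w_J=w$. The call has \emph{rounds} $j=0,\dots,J-1$. Rounds $j<j^*$ are \emph{early}, and the others are \emph{late}. There are $O(\log n)$ rounds, of which at most $L_r$ are late.

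\paragraph{Classes and tags.} Each edge independently joins one \emph{class}. For each round $j$ of each call there are a \emph{score} class and a \emph{probe} class, with probability $\sqrt{\rho_j}$ each, and an \emph{offer} class, with probability $w_j$. These probabilities sum to at most $\eps/2$. The \emph{main} class has probability $1-\eps$, and an \emph{idle} class takes the rest. Probe edges are used only in Section~\ref{sec:impl}.

Edges also get independent \emph{tags}. A score edge of round $j$ is \emph{marked} with probability $\ell_j$. An offer edge or main edge gets $R+1$ independent bits, where bit $r$ equals $1$ with probability $\lambda_r$. (Bit $R+1$ serves to count the final matching; its parameters $t,s,\lambda,\Xi$ are chosen as above.) Let $G^\circ$ consist of the main edges whose bits are all zero. Then
\begin{equation}\label{eq:Gcirc}
\E\,\mu(G^\circ)\ge(1-2\eps)\mu(G).
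\end{equation}

\begin{figure}[t]
\centerline{\framebox{\begin{minipage}{6.2in}
\begin{tabbing}
01.\ \ \= Let $F'$ and $\xi$ be as in Lemma~\ref{lem:estimator}, for the edges of $H_{r-1}$ whose bit $r$ is $1$.\\
02. \> $a(v),b(v),z(v)\leftarrow0$ for all $v\in V$.\\
03. \> {\sc For} $j=0$ to $J-1$:\\
04. \> \qquad\= $A_j\leftarrow\{v:z(v)\le1\}$. \ If $j<j^*$ then $P_j\leftarrow\{v:z(v)\le3\}$, else $P_j\leftarrow A_j$.\\
05. \> \> Put each node in $S_j$ independently with probability $\rho_j^2$.\\
06. \> \> {\sc For} each $v\in V$:\\
07. \> \> \qquad\= $W\leftarrow\{u\in S_j: uv\in\Gamma$ carries a marked score edge of this round$\}$.\\
08. \> \> \> $a(v)\leftarrow a(v)+\rho_j\sum_{u\in W\cap A_j}\xi_u$, \quad $b(v)\leftarrow b(v)+\rho_j\,|W\cap P_j|$.\\
09. \> \> \> $z(v)\leftarrow\max\{z(v),\,a(v),\,\eta\, b(v)\}$.\\
10. \> \> {\sc For} each pair of $\Gamma$ inside $A_j$, independently with probability $\rho_j^3$:\\
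 \> \> \> add to $H$ all offer edges of this round that lie on the pair.\\
11. \> $A_J\leftarrow\{v:z(v)\le1\}$.\\
12. \> Add to $H$ all main edges of $G[A_J,\Gamma]\setminus H$ whose first $r$ bits are zero.\\
13. \> {\sc Return} a local greedy matching of $H[F',\Gamma]$ (see Lemma~\ref{lem:greedy}).
\end{tabbing}
\end{minipage}}}
\caption{{\sc Match}$(\Gamma,F)$, on its $r$-th call.}\label{fig}
\end{figure}

We call the nodes of $A_j$ \emph{active}. The counter $a(v)$ estimates the load that $v$ receives from active nodes of $F'$. The counter $b(v)$ estimates its load from the larger set $P_j$. Both $A_j$ and $P_j$ shrink as $j$ grows. The edges added in step~(12) play the role of the underfull edges of~\cite{BKS23a}.

\paragraph{The order of exposure.} We reveal random choices as they are used. Round $j$ first reveals $S_j$, and bit $r$ of the edges in the $t$-balls of its nodes in $H_{r-1}$. It then reveals the members of its three classes, the marks, and the coins of step~(10). Step~(12) reveals, for each edge of $G[A_J,\Gamma]$, whether it is a main edge whose first $r$ bits are zero. Let $\mathcal F_j$ be everything revealed before round $j$ of the current call. This process queries one edge at a time, so the edges are independent given $\mathcal F_j$.

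An edge is \emph{open} if it is neither in $H$ nor in a score, probe or offer class that has been revealed. Let $Z_e$ be the prior probability of what is known about an open edge $e$. The idle class is never ruled out, so $\eps/2\le Z_e\le1$, and a round decreases $Z_e$ by a factor of at most $2$. Given $\mathcal F_j$, the edge $e$ is a marked score edge of round $j$ with probability $w_j/Z_e$. It is an offer edge of round $j$ with the same probability. For $uv\in\Gamma$, define
\[ q_j(uv):=1-\prod_{e\text{ open on }uv}(1-w_j/Z_e),\qquad y_j(uv):=\rho_j^3\,q_j(uv), \]
and set both to $0$ outside $\Gamma$. So $y_j(uv)$ is the conditional probability that step~(10) adds edges on an active pair $uv$. It is also the conditional mean of $\rho_j\one[u\in W]$ in step~(08). If $uv\in\Gamma$ carries $k$ open edges, then
\begin{equation}\label{eq:qlow}
q_j(uv)\ge\tfrac12\min(1,kw_j).
\end{equation}
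The function $x\mapsto1-\prod_e(1-xw_j/Z_e)$ is concave on $[0,8]$ and vanishes at $0$. Hence $q_{j+1}\le8q_j$ and $y_{j+1}\le512y_j$. Moreover $\sum_uy_0(uv)\le1$. It follows that for all sets $Y_0\supseteq Y_1\supseteq\cdots$, all $v$ and all $k$,
\begin{equation}\label{eq:growth}
\sum_{j\le k}\sum_{u\in Y_j}y_j(uv)\ \le\ 1+513\sum_{j<k}\sum_{u\in Y_j}y_j(uv).
\end{equation}

We first bound the total load $D(v):=\sum_j\one[v\in P_j]\sum_{u\in P_j}y_j(uv)$.

\begin{lem}\label{lem:load}
For each $v$ and $x\ge0$, with probability at least $1-e^{-x}$ we have $D(v)=O(1/\eta+x)$. In particular, $\E D(v)^2=O(\eta^{-2})$, and whp $D(v)=O_\eps(\log n)$ for all $v$.
\end{lem}
\begin{proof}
Let $d_j:=\sum_{u\in P_j}y_j(uv)$. Given $\mathcal F_j$, the increase $X$ of $b(v)$ in round $j$ is a sum of independent variables in $[0,1]$, with mean $d_j$. So $\E[e^{-X}\mid\mathcal F_j]\le e^{-d_j/2}$. Hence $\exp(\sum_{j<k}d_j/2-b(v))$, evaluated before round $k$, is a supermartingale. With probability at least $1-e^{-x}$ it never exceeds $e^x$. Let $k$ be the last round with $v\in P_k$. Before this round $b(v)\le3/\eta$, so $\sum_{j<k}d_j\le6/\eta+2x$. Now apply~\eqref{eq:growth}.
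\end{proof}

\begin{lem}\label{lem:degree}
The graph $H_r$ satisfies~\eqref{eq:inv}, and whp its maximum degree is $O_\eps(\log n)$.
\end{lem}
\begin{proof}
Let $X$ count the times that step~(10) adds edges on a pair at $v$. These events are conditionally independent within a round, and their conditional probabilities sum to at most $D(v)$ over all rounds. The supermartingale $\exp(\text{count}-2\cdot\text{sum of probabilities})$ shows that $X\le2D(v)+x$ with probability at least $1-e^{-x}$.

An edge added at $v$ in step~(12) was open in round $J-1$, and both its endpoints were in $P_{J-1}$. By~\eqref{eq:qlow}, its pair contributes at least $w_{J-1}^4/2$ to $D(v)$. So there are $O_\eps(D(v))$ such pairs. Both claims follow from Lemma~\ref{lem:load} and induction on $r$.
\end{proof}

\begin{lem}\label{lem:greedy}
In step~(13) we can return a local matching $M'$ with $\E|M'|\ge\frac12\E\,\mu(H_r[F',\Gamma])-\eta N$.
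\end{lem}
\begin{proof}
Delete from $H_r[F',\Gamma]$ the nodes with $\deg_{H_r}>d$. Color the nodes with $d'$ colors, using a fresh pairwise independent hash function. Delete each node that shares its color with another node within distance $2$. By~\eqref{eq:inv}, suitable constants $d\ll d'$ make the expected number of deleted nodes at most $\eta N$. The remaining pairs with two given colors are disjoint. Go through the color combinations in a fixed order, each time matching the pairs whose endpoints are both free. This rule is local, and it gives a maximal matching of the remaining graph.
\end{proof}

Next we show that $a(v)$ tracks the load from $F'$. Let $\Delta_j(v)$ be the change of $a(v)$ in round $j$, and put
\[ f_j(v):=\sum_{u\in A_j\cap F'}y_j(uv),\qquad \err(v):=\max_k\Big|\sum_{j<k}\one[v\in P_j]\big(\Delta_j(v)-f_j(v)\big)\Big|. \]

\begin{lem}\label{lem:noise}
$\E\sum_v\err(v)=O(\eta N)$.
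\end{lem}
\begin{proof}
Call $u$ \emph{clean} in round $j$ if at most $K$ nodes lie within distance $2t$ of $u$ in $H_{r-1}$, and none of them is in $S_0\cup\dots\cup S_{j-1}$. Let $U$ be the set of nodes that are unclean in some round. Then $\E|U|\le\beta N+KN\sum_j\rho_j^2\le2\beta N$. Write
\[ \Delta_j(v)-f_j(v)=\sum_{u\in A_j}\big(\rho_j\one[u\in W]\,\xi_u-y_j(uv)\one[u\in F']\big), \]
and split this sum according to whether $u$ is clean.

The term of an unclean $u$ has conditional expected absolute value at most $2\Xi y_j(uv)$. Summing over all rounds and all $v\in P_j$, and using Cauchy--Schwarz, these terms contribute at most
\[ 2\Xi\cdot\E\sum_{u\in U}D(u)\le2\Xi\sqrt{2\beta N\cdot O(N/\eta^2)}=O(\eta N). \]

If $u$ is clean, none of the bits that determine $\xi_u$ has been revealed. These bits are independent of $W$, because edges of $H_{r-1}$ are not open. By Lemma~\ref{lem:estimator}, the term of $u$ has conditional mean at most $\eta^2y_j(uv)$ in absolute value. These means contribute at most $\eta^2D(v)$ to $\err(v)$, which is $O(\eta)$ in expectation.

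What remains is a martingale. The term of a clean $u$ has conditional variance at most $\rho_j\Xi^2y_j(uv)$. It is independent of the terms of all clean nodes at distance more than $2t$ from $u$. So the variance of round $j$ is at most $Kw\Xi^2\sum_{u\in P_j}y_j(uv)$, and the total variance is at most $Kw\Xi^2\,\E D(v)=O(\eta^3)$. By Doob's inequality, the martingale contributes $O(\eta)$ to $\E\,\err(v)$.
\end{proof}

\begin{lem}\label{lem:approx}
{\sc Match} satisfies~\eqref{eq:oracle} for an absolute constant $c_0>0$.
\end{lem}
\begin{proof}
Let $Z:=F'\setminus A_J$. After step~(12), all of $G^\circ[A_J,\Gamma]$ is in $H_r$. Therefore
\begin{equation}\label{eq:cover}
\mu(G^\circ[F,\Gamma])\le|F\setminus F'|+|Z|+\mu(H_r[F',\Gamma]).
\end{equation}
We have $\E|F\setminus F'|\le\eta N$. By~\eqref{eq:cover} and Lemma~\ref{lem:greedy}, it suffices to prove that
\begin{equation}\label{eq:goal}
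\E|Z|\le O(1)\cdot\E\,\mu(H_r[F',\Gamma])+O(\eta N).
\end{equation}

Let $\Phi(v):=\sum_j\one[v\in P_j]f_j(v)$ and $x(v):=\sum_j\one[v\in A_j]f_j(v)$. Before the last round with $v\in P_j$ we have $a(v)\le3$. So~\eqref{eq:growth} gives an absolute constant $c_1$ with
\begin{equation}\label{eq:phi}
x(v)\le\Phi(v)\le c_1(1+\err(v)).
\end{equation}
A node $v\in Z$ became inactive because $a(v)>1$ or because $b(v)>1/\eta$. In the first case $x(v)\ge1-\err(v)$. By Markov's inequality, the expected number of nodes in the second case is at most
\[ \eta\cdot\E\sum_j\sum_{v\in A_j\cap F'}\sum_{u\in P_j}y_j(uv)=\eta\cdot\E\sum_u\Phi(u)=O(\eta N). \]
Thus $\E\sum_{v\in F'}x(v)\ge\E|Z|-O(\eta N)$.

Call $v$ \emph{safe} in round $k$ if $\sum_{j\le k}\one[v\in A_j]f_j(v)\le2c_1$. This is determined by $\mathcal F_k$. By~\eqref{eq:phi}, a node that is ever unsafe has $x(v)\le2c_1\err(v)$. Form a multigraph $Y$ by recording a pair inside $F'$ each time step~(10) adds edges on it while both endpoints are safe. Then
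\[ \E|Y|\ge\tfrac12\,\E\sum_{v\in F'}x(v)-2c_1\,\E\sum_v\err(v)\ge\tfrac12\E|Z|-O(\eta N). \]
Let $d_v$ be the degree of $v$ in $Y$, with multiplicity. Given that a pair at $v$ is recorded in round $j$, the expected number of other records at $v$ in rounds $j,j+1,\dots$ is at most $2c_1$. Hence $\E[d_v(d_v-1)]\le4c_1\E d_v$, and so $\E\sum_vd_v^2=O(\E|Y|)$.

Order $Y$ at random and keep each record that precedes all records meeting it. This shows that $\mu(Y)\ge\sum_{uv\in Y}1/(d_u+d_v)$. Since $\sum_{uv\in Y}(d_u+d_v)=\sum_vd_v^2$, Cauchy--Schwarz yields
\[ (\E|Y|)^2\le\E\,\mu(Y)\cdot\E\sum_vd_v^2 . \]
So $\E|Y|=O(\E\,\mu(Y))$. As $\mu(Y)\le\mu(H_r[F',\Gamma])$, this proves~\eqref{eq:goal}.
\end{proof}

\paragraph{The output.} Let $M$ be the local matching from Lemma~\ref{lem:boost}, and let $F$ be its set of matched nodes. Define $F'$ and $\xi$ as in step~(01), with $r=R+1$. Let $\bar\xi$ be the average of $\xi_v$ over $\lceil\log^2n\rceil$ independent uniformly random nodes. We output $\tilde\mu:=N\bar\xi/2-\eps N$.

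\begin{lem}\label{lem:output}
We have $\tilde\mu\le\mu(G)$ with probability $1-O_\eps(n^{-1/4})$, and $\tilde\mu\ge\mu(G)-O(\sqrt\eps)N$ with probability $1-O(\sqrt\eps)$.
\end{lem}
\begin{proof}
Condition on $H_R$ and the seeds, and assume the degree bound of Lemma~\ref{lem:degree}. Each $\xi_v$ is independent of all but $\polylog(n)$ of the others, so $\sum_v\xi_v$ has variance at most $N\cdot\polylog(n)$. Recall that $N\ge n^{1/3}$. By Lemma~\ref{lem:estimator} and the inequalities of Chebyshev and Hoeffding, $|N\bar\xi-|F'||\le2\eps N$ with probability $1-O_\eps(n^{-1/4})$. We always have $|F'|/2\le|M|\le\mu(G)$. By Lemma~\ref{lem:boost} and~\eqref{eq:Gcirc}, $\E[\mu(G)-|F'|/2]=O(\eps N)$. Markov's inequality completes the proof.
\end{proof}

\section{Implementation}\label{sec:impl}

\subsection{$(1,\eps N)$-Approximation on Multigraphs}

This subsection proves the following theorem.

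\begin{thm}\label{thm:add}
For every $\eps>0$ there are a $c>0$ and an algorithm with the following guarantee. It is given $n,N,m$ and a random-order stream of the $m\le n^2$ edges of an $N$-node multigraph $G$, where $n^{1/3}\le N=O_\eps(n)$. It uses $O_\eps(n/2^{(\log n)^c})$ bits, reads at most $\eps m$ edges in expectation, and returns $\tilde\mu$ with
\[ \Pr[\tilde\mu>\mu(G)]=O_\eps(n^{-1/4})\qquad\text{and}\qquad\Pr[\tilde\mu<\mu(G)-\eps N]\le\eps. \]
\end{thm}

We compute the output of the schematic algorithm while storing only a small part of $H$. The seeds are stored. The sets $S_j$ of late rounds and the coins of step~(10) are drawn one entry at a time, when first needed, and then remembered. We build up the rest of the implementation in five steps.

\paragraph{Step 1: Drawing the tags lazily.} We may assume that the edges have independent uniform arrival times in $[0,1]$. Every time interval below is a union of cells of a grid with spacing $w_0$, so we need only the cell of each edge. We generate the number of edges in successive cells from the appropriate binomial distributions, in $O(\log n)$ space. The class of an edge is drawn when it arrives.

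Tags are \emph{not} drawn on arrival. To \emph{ask} for a tag $\tau$ of some class on some pairs, we reserve the next time interval, of length $\Pr[\tau]$. The edges of that class that arrive on those pairs in that interval receive the tag $\tau$. No tag of a class is asked for twice on the same pair. Different classes may share an interval. Apart from probe edges, the algorithm ignores every edge that does not receive a tag. For the analysis, give each untagged edge a tag at the end, drawn conditionally on not being one that was asked for on its pair.

\begin{claim}\label{cl:lazy}
The tags have the distribution of Section~\ref{sec:schematic}. This holds even conditionally on the classes, the arrival times of the probe edges, and the other random choices of the schematic algorithm.
\end{claim}
\begin{proof}
Condition also on the outcomes of all earlier asks. The untagged edges are then independent. Suppose the tags already asked for on an untagged edge have total probability $p$. Its arrival time is uniform on a set of measure $1-p$ that contains the entire future. So a new ask for $\tau$ succeeds with probability $\Pr[\tau]/(1-p)$, just as if the tag had been drawn in advance. On success, the position of the edge within the interval is uniform and independent of everything else.
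\end{proof}

Thus the stream defines one execution of the schematic algorithm, with the correct distribution. From now on $A_j,P_j,\xi$ and $H$ refer to this execution.

\paragraph{Step 2: Running the early rounds.} Fix a call, and let $S:=\bigcup_{j<j^*}S_j$. Whp $|S|=O((\theta^2N+1)\log n)$. Suppose we know $\xi$ on $S$; Step 5 explains how. For $j=0,\dots,j^*-1$, we ask for the marks of round $j$ on all pairs between $S$ and $S_j$, and update the counters of the nodes of $S$. This produces the \emph{table} of the call, which lists $S_j\cap A_j$, $S_j\cap P_j$ and the values of $\xi$ on them, for each early round.

Given the table, we can \emph{rate} any node $u\notin S$ in the same way, by asking for marks on the pairs between $u$ and $S_j$. This tells us which of $A_0,\dots,A_{j^*}$ contain $u$, and it gives the counters of $u$ if $u$ is still active. The result is stored permanently, so a node is rated at most once per call. The nodes of $S$ count as rated.

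Any number of nodes can be rated in parallel, in time $\sum_{j<j^*}\ell_j\le\sqrt\theta$. To avoid counting parallel edges twice, a node keeps a list of the neighbors it has counted. It can stop once $z>3$, so the list has $O_\eps(1/\theta)$ entries.

\paragraph{Step 3: Probing a node.} We cannot afford to rate every node that we meet. A \emph{probe} of $u$ is a trial run of the same computation, which is forgotten afterwards. It may start at any grid time, and it uses consecutive intervals of lengths $\ell_0,\ell_1,\dots$. In round $j$, the probe edges of that round which arrive in the corresponding interval replace the marked score edges. A probe \emph{passes} as long as its value of $z$ is at most $2$.

\begin{claim}\label{cl:probe}
Whp the following holds for every call, node $u$, starting time and $i\le j^*$. If $u\in A_i$, then the probe passes rounds $0,\dots,i-1$. If the probe passes these rounds, then the true value $z(u)$ before round $i$ is at most $3$.
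\end{claim}
\begin{proof}
Condition on $\mathcal F_j$, on $S_j$, and on the bits that determine $\xi$ on $S_j$. An open edge $e$ is a probe edge of round $j$ that arrives in a given interval of length $\ell_j$ with probability $w_j/Z_e$. So the changes to $a(u)$ and $b(u)$ have the same distribution in the probe as in the true round. Let $\bar b_j$ be the conditional mean of the change to $b(u)$.

Each change is a sum of independent terms bounded by $\theta\Xi$, with total variance at most $\theta\Xi^2\bar b_j$. By Bernstein's inequality, it is within $\theta^{1/3}(1+\bar b_j)$ of its mean, except with probability $\exp(-\Omega(\theta^{-1/3}/\Xi^2))$. Take a union bound over all nodes, rounds and grid times.

If either version of $z(u)$ is at most $3$ before round $i$, then its value of $b(u)$ is at most $3/\eta$. This forces $\sum_{j<i}\bar b_j=O(1/\eta)$. So the two versions of $z(u)$ differ by $O_\eps(\theta^{1/3}\log n)<1$, and both statements follow.
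\end{proof}

\paragraph{Step 4: Taking one hop.} We will follow three kinds of tagged edges. Each kind has a list of \emph{requirements} $(r,i)$.
\begin{itemize}
\item A marked score edge of a late round of call $r$ has the requirement $(r,j^*)$.
\item An offer edge of round $j$ of call $r$ has the requirement $(r,\min(j,j^*))$.
\item A main edge whose first nonzero bit is $r'$ has the requirements $(r,j^*)$ for all $r<r'$.
\end{itemize}
Here $j^*$ is that of call $r$. An edge $uv$ is \emph{relevant} if, for at least one of its requirements $(r,i)$, call $r$ has $uv\in\Gamma$ and $u,v\in A_i$. Every edge of $H$ with a nonzero bit is relevant. So is every marked edge that affects an active node in a late round, because $P_j=A_j$ in those rounds.

A \emph{hop} starts from a set $X$ of nodes, already rated for the calls involved. It finds all relevant edges at $X$ with specified classes and tags. For each such class and tag, it asks for the tag on all pairs that meet $X$ and on which it has not been asked for before. To recognize those pairs, we remember the sets $X$ of earlier hops.

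Suppose that an edge $vu$ with $v\in X$ receives the tag. For each requirement $(r,i)$ such that $vu\in\Gamma$ and $v\in A_i$, we start a probe of $u$ through rounds $0,\dots,i-1$ of call $r$. If such a probe for this pair is already running or has passed, we only increase a counter attached to it. When a probe fails, we forget it and its counter.

After all probes have ended, we rate the surviving nodes and permanently store the relevant edges, as counts per pair, class and tag. Finally, we add to $X$ the other endpoints of all stored edges at $X$ that have the specified classes and tags, and rate these nodes. By Claim~\ref{cl:probe}, no relevant edge is lost once its tag has been asked for.

\begin{claim}\label{cl:hop}
Whp the following holds in every hop, for every class, tag, requirement $(r,i)$ and node $v\in X\cap A_i$. At any time, at most $\theta_r^{-5}$ probes started from $v$ are running or have passed. Also, at most $\theta_r^{-5}$ pairs at $v$ carry an edge of this class that is relevant through $(r,i)$.
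\end{claim}
\begin{proof}
All quantities refer to call $r$. We use the bounds $D(v),\deg_H(v)=O_\eps(\log n)$ from Lemmas~\ref{lem:load} and~\ref{lem:degree}. An edge of the class is either in $H_{r-1}$ or open in every round before $i$. Edges of the first type lie on only $O_\eps(\log n)$ pairs at $v$, so we consider the second type. For $vu\in\Gamma$, let $m_u$ be their number on $vu$.

We first count the probes that are in round $k<i$ at a given grid time. Each was started by an edge that arrived in the preceding interval of length $3\ell_k$. For $k=0$, this interval contains $O(\log n)$ edges whp, as $n^2\ell_0=o(1)$.

For $k\ge1$, let $Q$ be the set of nodes that pass rounds $0,\dots,k-1$ for some starting time. Condition on the classes, the arrival times of all probe edges, and everything before the hop. This fixes $Q$. We will see that the algorithm ends before time $1/2$. So the edges counted by $m_u$ fall into the interval independently, each with probability at most $6\ell_k$. By Claim~\ref{cl:probe} we have $Q\subseteq P_{k-1}$, and also $v\in P_{k-1}$. Using~\eqref{eq:qlow}, the conditional expected number of probes is at most
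\[ \sum_{u\in Q}\min(1,6m_u\ell_k)\le O(\ell_k/w_{k-1})\sum_{u\in P_{k-1}}q_{k-1}(uv)=O\big(\theta^{-1/2}\cdot D(v)/\theta^3\big). \]
By a Chernoff bound, whp the number itself is at most $\theta^{-4}$. There are $O(\log n)$ values of $k$.

It remains to count the nodes $u$ with $m_u\ge1$ and with $z(u)\le3$ before round $i$. This covers both the probes that have passed and the relevant pairs. If $i=j^*$, then each such $u$ lies in $P_{j^*-1}$. By~\eqref{eq:qlow} it contributes $\Omega(\theta^4)$ to $D(v)$, so there are $O_\eps(\theta^{-4}\log n)$ of them. If $i<j^*$, then the class is the offer class of round $i$, and each such $u$ lies in $P_i$. Given $\mathcal F_i$, their number is a sum of independent indicators with mean $\sum_{u\in P_i}q_i(uv)\le D(v)/\theta^3$. So whp it is at most $\theta^{-4}$.
\end{proof}

\paragraph{Step 5: Computing $\xi$.} Suppose that the tables of calls $1,\dots,r-1$ are stored. To compute the values $\xi$ of call $r$ on a set $X_0$, we set $X\leftarrow X_0$ and rate its nodes for these calls. Then, for $r'=r,r-1,\dots,2$, we do the following.
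\begin{itemize}
\item[(a)] Take $t_{r'}$ hops along the edges whose bit $r'$ is $1$, in the main class and in the offer classes of calls before $r'$.
\item[(b)] For each late round of call $r'-1$, from the last to the first, take one hop along its marked edges.
\end{itemize}

To see that this collects enough information, read the hops backwards. The values $\xi$ of call $1$ need no edges, so they are known on the final set $X$. Suppose the values $\xi$ of call $r'-1$ are known on the set that leaves (b). The rating gives the state of each of its nodes before the first late round. Here the state of a node is its counters if it is active, and otherwise the round in which it became inactive.

If the states before round $j$ are known on the set that leaves the hop for round $j$, then the states after round $j$ are known on the set that enters that hop. So $A_0,\dots,A_J$ of call $r'-1$ are known on the set that leaves (a). The same holds for all earlier calls, by induction and because $X$ only grows. This information determines which edges found in (a) belong to $H_{r'-1}$, and to which links. Hence we know the sampled $t_{r'}$-ball of every node that enters (a). By Lemma~\ref{lem:estimator}, this gives its value $\xi$ for call $r'$.

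\medskip
The complete algorithm is now as follows. For $r=1,\dots,R$, run Step 5 with $X_0$ equal to the set $S$ of call $r$, and then build the table of call $r$ as in Step 2. Finally, run Step 5 with $r=R+1$ on $\lceil\log^2n\rceil$ random nodes, and output $\tilde\mu$.

\paragraph{Proof of Theorem~\ref{thm:add}.} We first check that the stream is long enough. In one run of Step 5, the asks in (a) take time $t_{r'}\lambda_{r'}$ for each $r'$. Those in (b) take time $\sum_{j^*\le j<J}\sqrt{w_j}\le\sqrt w$. By the choice of parameters, the total over all $R+1$ runs is at most $\eps/5$. There are $O_\eps(\log n)$ hops. Probing and rating add $O_\eps(\sqrt{\theta_1})$ time per hop or table, which is $o(1)$ in total. So the algorithm stops before time $\eps$.

By Claims~\ref{cl:lazy} and~\ref{cl:probe}, whp it returns the output of the schematic algorithm. Thus Lemma~\ref{lem:output} gives the approximation guarantee, after rescaling $\eps$.

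We now bound the space. Building and storing the table of call $r$ takes
\[ (\theta_r^2N+1)\cdot\theta_r^{-1}\cdot\polylog(n)\le\theta_rN\cdot\polylog(n)+n^{o(1)} \]
bits. For $r\ge2$, Step 5 makes $O_\eps(L_{r-1})$ hops, and all their requirements concern calls before $r$. By Claim~\ref{cl:hop}, a hop multiplies $|X|$ by at most $\theta_{r-1}^{-O(1)}$, and it uses at most $|X|\cdot\theta_{r-1}^{-O(1)}$ bits. So Step 5 uses $|X_0|\cdot2^{O_\eps(L_{r-1}^2)}$ bits, including everything that it stores permanently.

For $r\le R$, this is at most $\theta_rN+n^{o(1)}$, because $L_r=L_{r-1}^3$. (Rapidly decreasing sampling rates are used for the same purpose in~\cite{BKS23b}.) For $r=R+1$, it is $n^{o(1)}$, because $L_R^2\le(\log n)^{2/3}$. The total is
\[ 4^{-L_1}N\cdot\polylog(n)+n^{o(1)}=O_\eps\big(n/2^{(\log n)^c}\big),\qquad\text{where }c=3^{-R}. \]
This bound holds whp. To make it unconditional, the algorithm stops and returns $0$ if it is about to exceed it.\qed

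\subsection{$(1+\eps)$-Approximation}\label{sec:mult}

We remove the additive error by the standard technique of hashing the nodes; see, e.g.,~\cite{AKL17}. This is the reason for allowing parallel edges above.

\paragraph{Proof of Theorem~\ref{thm:main}.} Let $G$ be the input graph, with $m$ edges, and let $\mu=\mu(G)$. Let $N_0$ be the least power of two with $N_0\ge n^{1/3}$. For each power of two $N\in[N_0,n/\eps^2]$, map the nodes to $[N]$ by a pairwise independent hash function. Merging nodes cannot increase the matching size.

For $N=N_0$, store the adjacency matrix of the merged graph, in $O(n^{2/3})$ bits, and compute its matching size exactly. For every larger $N$ and every $\hat m=\lceil(1+\eps^2)^i\rceil\le n^2$, apply Theorem~\ref{thm:add} with accuracy $\eps^3$ to the images of the first $\hat m$ edges. Given the set of these edges, their order is uniform. Discard the copies with $\hat m>m$, and output the largest remaining estimate.

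There are $O_\eps(\log^2n)$ copies, so the space bound holds with a smaller $c$. By a union bound, with probability $1-o(1)$ no estimate exceeds $\mu$.

For the lower bound, take the least $N$ in our range with $N\ge\mu/\eps^2$, and the largest $\hat m\le m$. Fix a maximum matching. Each of its edges misses the first $\hat m$ positions with probability at most $\eps^2$. One of its endpoints collides with another matched node with probability at most $4\mu/N\le4\eps^2$. By Markov's inequality, with probability at least $1-5\eps$ the merged graph has a matching of size $(1-\eps)\mu$.

If $N=N_0$, its matching size is computed exactly. Otherwise $N<2\mu/\eps^2$, so with probability at least $1-\eps^3$ the additive error is at most $\eps^3N\le2\eps\mu$. Rescaling $\eps$ proves the theorem.\qed

\appendix

\section{Proof of Lemma~\ref{lem:estimator}}\label{app:estimator}

We first estimate whether a set is empty from a sample of it. Signed estimators for this task are classical in statistics~\cite{GT56,WY19}. We need only their existence, but with a weighted error bound.

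\begin{claim}\label{cl:g}
For all $s$ and $\lambda,\zeta\in(0,1)$ there is a finitely supported $g:\{0,1,\dots\}\to\mathbb Q$ with $g(0)=1$ such that $\psi(d):=\E\,g(\mathrm{Bin}(d,\lambda))$ satisfies $\sum_{d\ge1}(d+1)^s|\psi(d)|\le\zeta$.
\end{claim}
\begin{proof}
Consider the Banach space of sequences with norm $\sum_{d\ge0}(d+1)^s|x_d|$. It contains the sequences $e_i(d)=\binom di\lambda^i(1-\lambda)^{d-i}$ for all $i\ge0$. A continuous linear functional on it is given by a sequence $(c_d)$ of polynomial growth, so $\sum_dc_dx^d$ is analytic in the open unit disc. If the functional vanishes on every $e_i$, then this function and all its derivatives vanish at $1-\lambda$, which forces $c=0$. By the Hahn--Banach theorem, the span of the $e_i$ is dense.

Approximate the sequence $(1,0,0,\dots)$ closely by a finite rational combination $\psi=\sum_ig(i)e_i$, and divide by $\psi(0)=g(0)$.
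\end{proof}

Fix $v$. A \emph{candidate} is a set $T$ of at most $s$ links of $H$ that equals the $t$-ball of $v$ in the graph $T$. Its \emph{inner} nodes are those at distance less than $t$ from $v$ in $T$. Let $d(T)$ be the number of edges of $H$ that touch an inner node and belong to links outside $T$. Then $d(T)=0$ exactly when $T$ is the $t$-ball of $v$ in $H$.

Let $\chi(T)=1$ if the rule for $F$ accepts $T$, and let $\chi(T)=0$ otherwise. Let $n(T)$ be the number of sampled edges among the $d(T)$ edges above. For a link $e$, let $m_e\ge1$ be its number of edges, and $n_e$ its number of sampled edges. Define
\[ \xi_v:=\sum_T\chi(T)\,g(n(T))\prod_{e\in T}\big(1-g(n_e)\big). \]

There are at most $C_s(d+1)^s$ candidates with $d(T)\le d$, where $C_s$ depends only on $s$. Indeed, the inner nodes of such a candidate have degree at most $d+s$. Listing $T$ in breadth-first order, we can specify each link by naming one of at most $s+1$ earlier nodes and one of its at most $d+s$ links.

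Since $g(0)=1$, a term of $\xi_v$ vanishes unless every link of $T$ has a sampled edge and $n(T)$ is in the support of $g$. So $\xi_v$ depends only on the sampled $t$-ball and its edge counts. The bound on the number of candidates, applied to the sampled graph, bounds the number of nonzero terms. This gives $\Xi$.

The factors in one term depend on disjoint sets of edges. Hence
\[ \E\,\xi_v=\sum_T\chi(T)\,\psi(d(T))\prod_{e\in T}\big(1-\psi(m_e)\big). \]
Each $|\psi(m_e)|$ is at most $\zeta$. The terms with $d(T)=0$ therefore contribute $\one[v\in F']$, up to an error of $(1+\zeta)^s-1$. The other terms contribute at most $2^sC_s\sum_{d\ge1}(d+1)^s|\psi(d)|\le2^sC_s\zeta$ in absolute value. For small $\zeta$, the total error is at most $\delta$.\qed

\section{Proof of Lemma~\ref{lem:boost}}\label{app:boost}

We start with $M=\emptyset$ and improve it in phases. Let $k_0:=\lceil1/\eps\rceil$. A phase picks $k\in[k_0]$ uniformly at random. It then colors the nodes by a fresh $2k_0$-wise independent hash function, with between $2k_0$ and $4k_0$ colors. We draw the values of $k$ for all phases in advance. The analysis of Section~\ref{sec:schematic} applies to each fixed choice of them, and we use~\eqref{eq:oracle} for each such choice.

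For $1\le i\le k$, an \emph{$i$-path} is a sequence $v_{2i-1},\dots,v_{2k}$ such that $v_h$ has color $h$, each $v_{2h-1}v_{2h}$ is an edge of $G$, each $v_{2h}v_{2h+1}$ is in $M$, and $v_{2k}$ is unmatched. A $1$-path that starts at an unmatched node is an augmenting path. Let $\nu_i(X)$ be the maximum number of node-disjoint $i$-paths that start in $X$ and have all their edges $v_{2h-1}v_{2h}$ in $G^\circ$.

\begin{claim}\label{cl:paths}
For all $i$ and $\delta>0$ there is a $\gamma>0$ such that the following holds for all small enough $\eta$. For any local set $X$, a bounded number of calls yields a local family $\mathcal P$ of disjoint $i$-paths that start in $X$, with $\E|\mathcal P|\ge\gamma(\E\,\nu_i(X)-\delta N)$. Both $\gamma$ and the number of calls depend only on $k-i$, $\delta$ and $c_0$.
\end{claim}
\begin{proof}
We may assume that all nodes of $X$ have color $2i-1$. Let $\Gamma_i$ be the set of pairs with colors $2i-1$ and $2i$. For $i=k$, call {\sc Match}$(\Gamma_k,X\cup Y)$, where $Y$ is the set of unmatched nodes of color $2k$.

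For $i<k$, let $\gamma'$ be the constant for $i+1$ and $\delta/3$, and put $q:=\lceil3/(\gamma'\delta)\rceil$. Set $X_1:=V$. For $h=1,\dots,q$, find a family $\mathcal P_h$ of $(i+1)$-paths that start in $X_h$, and obtain $X_{h+1}$ by removing their starting nodes. The families have disjoint sets of starting nodes, so $\E|\mathcal P_h|\le N/q$ for some $h$. By induction,
\[ \E\,\nu_{i+1}(X_{q+1})\le\E\,\nu_{i+1}(X_h)\le2\delta N/3 . \]

Let $Y$ be the set of nodes of color $2i$ whose mate in $M$ starts a path of some $\mathcal P_h$. Among $\nu_i(X)$ disjoint $i$-paths, at most $\nu_{i+1}(X_{q+1})$ have their third node in $X_{q+1}$. The first edges of the others form a matching of $G^\circ[X\cup Y,\Gamma_i]$. So if $\eta\le c_0^2\delta/3$, then {\sc Match}$(\Gamma_i,X\cup Y)$ returns at least $c_0(\E\,\nu_i(X)-\delta N)$ pairs in expectation.

Each returned pair leads, through an edge of $M$, to the start of a path in exactly one family. Pick $h\in[q]$ at random, and extend the pairs that lead to $\mathcal P_h$. The resulting paths are disjoint, and each node can find its path by a local rule. This proves the claim with $\gamma=c_0/q$.
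\end{proof}

In each phase we apply Claim~\ref{cl:paths} with $i=1$ to the set $X$ of unmatched nodes, and augment $M$ along the paths found. The matching stays local.

The symmetric difference of $M$ with a maximum matching of $G^\circ$ contains at least $\mu(G^\circ)-|M|$ disjoint augmenting paths. At most $\eps N$ of them have more than $2k_0$ nodes. Each of the others becomes a $1$-path with probability at least $p:=k_0^{-1}(4k_0)^{-2k_0}$. Take $\delta=p\eps$, and let $\gamma$ be the smallest constant from Claim~\ref{cl:paths} over all $k$. Then a phase increases $\E|M|$ by at least
\[ \gamma p\,\big(\E\,\mu(G^\circ)-\E|M|-2\eps N\big). \]
Since $|M|$ never decreases and never exceeds $N/2$, after $\lceil1/(\gamma p\eps)\rceil$ phases we have $\E|M|\ge\E\,\mu(G^\circ)-3\eps N$. The number of calls and the required value of $\eta$ depend only on $\eps$ and $c_0$.\qed

\end{document}
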